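# The sharp Hardy uncertainty principle for the generalized Korteweg–de Vries equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly for which $a,b,T>0$ two distinct solutions of a generalized KdV equation can have a difference that decays like $e^{-ax^{3/2}}$ at time $0$ and like $e^{-bx^{3/2}}$ at time $T$, as $x\to+\infty$. The threshold is an explicit algebraic curve, independent of the nonlinearity, and it is attained by nonlinear solutions. In particular, the optimal constant in the uniqueness theorem of Escauriaza, Kenig, Ponce and Vega is $\frac23(2\sqrt3-3)^{-1/4}$. The same method answers, with the sharp constant, a question of Isaza, Linares and Ponce on superexponentially decaying solutions of semilinear Schrödinger equations.

## 1. Introduction

We consider real solutions of
$$\partial_tu+\partial_x^3u+\partial_xf(u)=0,\qquad f\in C^\infty(\mathbb R;\mathbb R),\quad f(0)=f'(0)=0. \tag{1.1}$$
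The $k$-generalized KdV equation is the case $f(u)=u^{k+1}/(k+1)$. We write $x_+=\max(x,0)$.

Hardy's uncertainty principle [5] says how fast a free Schrödinger wave can decay at two different times. Escauriaza, Kenig, Ponce and Vega [3] extended it, with the sharp constant, to Schrödinger equations with potentials and to differences of nonlinear solutions. Endpoint examples with specially designed potentials are given in [3, 4].

For the $k$-generalized KdV equation, the best previous results known to us are the following.

* After work of Zhang [15], Robbiano [14] and Kenig–Ponce–Vega [11], Escauriaza, Kenig, Ponce and Vega [2] proved the following theorem, which we quote in the form given in [8, 12]. There is a constant $c_0$ such that two solutions in $C([0,1];H^4\cap L^2(x^2dx))$ coincide if their difference belongs to $L^2(e^{c_0x_+^{3/2}}dx)$ at $t=0$ and $t=1$. The constant $c_0$ is not specified.
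* Isaza, Linares and Ponce [8] showed that decay of order $3/2$ persists forward in time, with a decreasing coefficient. Thus the exponent $3/2$ is correct, and the theorem of [2] is close to optimal. Isaza and León [7] found the optimal coefficient for this forward persistence.

These results leave the uniqueness threshold undetermined. We determine it, including the critical case.

Call a pair $u_1,u_2$ of real distributional solutions of (1.1) on $(0,T)\times\mathbb R$ *admissible* if
$$u_j\in L^\infty_{t,x},\qquad \partial_xu_j\in L^1_tL^\infty_x,\qquad u_1-u_2\in C([0,T];L^2).$$
Any two solutions in $C([0,T];H^s)$ with $s>3/2$ are admissible. The individual solutions need not decay, so periodic and step-like backgrounds are allowed.

Given $a,T>0$, define $r\in(0,\frac12)$ and $b_*=b_*(a,T)>0$ by
$$9a^2T=\frac{r^2}{1-2r},\qquad 9b_*^2T=\frac1{r(2-r)}. \tag{1.2}$$
Equivalently,
$$\frac{3b_*\sqrt T}{\sqrt{9b_*^2T-1}}-\frac{3a\sqrt T}{\sqrt{9a^2T+1}}=1 .$$

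**Theorem 1.** *Let $a,b,T>0$.*

*(i) Suppose $b>b_*(a,T)$. If $u_1,u_2$ is an admissible pair and*
$$e^{ax_+^{3/2}}(u_1-u_2)(0)\in L^2,\qquad e^{bx_+^{3/2}}(u_1-u_2)(T)\in L^2, \tag{1.3}$$
*then $u_1\equiv u_2$.*

*(ii) Suppose $b\le b_*(a,T)$. Then (1.1) has a nonzero real solution $u_1\in C([0,T];H^2)$, with Schwartz initial data, such that (1.3) holds with $u_2=0$.*

The flow preserves the Schwartz class [9], so the solutions in (ii) also lie in the class considered in [2].

**Corollary 2.** *(a) For admissible pairs, the condition that $u_1-u_2\in L^2(e^{c_0x_+^{3/2}}dx)$ at $t=0$ and $t=T$ forces $u_1\equiv u_2$ if and only if*
$$c_0\sqrt T>\tfrac23\,(2\sqrt3-3)^{-1/4}=0.8077\ldots$$
*(b) Suppose the initial data of an admissible pair are distinct but agree on a right half-line. Then for every $t\in(0,T]$ the difference has exactly the decay rate of the Airy kernel:*
$$\limsup_{X\to\infty}X^{-3/2}\log\|(u_1-u_2)(t)\|_{L^2(X,\infty)}=-\frac{2}{\sqrt{27t}}.$$

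In [8, Remark (d) after Theorem 1.3] the authors consider
$$\partial_tv=i(\partial_x^2v+\mathcal N(v)),\qquad \mathcal N\in C^2(\mathbb C;\mathbb C),\quad \mathcal N(0)=0,\quad D\mathcal N(0)=0, \tag{1.4}$$
where derivatives are taken in the real sense. They ask whether there are nontrivial solutions that stay in $L^2(e^{a_0x_+^{1+\epsilon}}dx)$ on a time interval, for some $\epsilon>0$. The answer is yes, even with $\epsilon=1$.

**Theorem 3.** *Let $\gamma,T>0$. Equation (1.4) has a nonzero solution $v\in C([0,T];H^1)$ with $\sup_{0\le t\le T}\|e^{\gamma x_+^2}v(t)\|_2<\infty$ if and only if $\gamma\le 1/(4T)$.*

The uniqueness theorem of [3] assumes decay in both directions. One-sided uncertainty principles for the Fourier transform itself appear in [13].

**Method.** For uniqueness, we attach to $u_1-u_2$ a function that records its exponential decay rate. A local Carleman estimate shows that this function is a viscosity supersolution of a second-order equation. We then slide explicit barriers underneath it. The Carleman estimate is an instance of Hörmander's pseudoconvexity method [6], and the rate function is analogous to the half-relaxed limits of [1]. The idea of improving a decay rate up to an extremal profile comes from [3].

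For existence, we start Duhamel's integral at a time that depends on the complex frequency, and restore holomorphy by solving a $\bar\partial$-equation. A simpler forward/backward splitting of frequencies is used in [2, 11].

## 2. The extremal rates

Put $\kappa=2/\sqrt{27}$. For $A>0$ and $\lambda,x\ge0$,
$$\lambda x\le A\lambda^3+\kappa A^{-1/2}x^{3/2},\qquad\text{with equality when }x=3A\lambda^2. \tag{2.1}$$

Let $\zeta\in\mathbb C\setminus(-\infty,0]$ with $\operatorname{Im}\zeta\le0$. For $t\ge0$ define $A=A_\zeta(t)>0$ and $\tau=\tau_\zeta(t)\ge0$ by
$$t+\zeta=\frac{A}{(1+i\tau)^2}. \tag{2.2}$$
Then $\kappa A^{-1/2}=\kappa\operatorname{Re}(t+\zeta)^{-1/2}$. This is the decay rate of the Airy kernel at the complex time $t+\zeta$.

**Lemma 4.** *(a) We have $A'=1-3\tau^2$ and $A\tau'=-\tau(1+\tau^2)$. Consequently $A'\le1$ and*
$$3AA''=2(1-A')(4-A').$$
*(b) For $z=\lambda+i\xi$ with $\lambda,\xi\ge0$,*
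$$A\lambda^3-\operatorname{Re}\big((t+\zeta)z^3\big)=\frac{A}{(1+\tau^2)^2}(\xi-\tau\lambda)^2\big((3+\tau^2)\lambda+2\tau\xi\big)\ge0 .$$
*(c) For $0<r<\frac12$ and $t\ge0$, we have $r^3A_\zeta(0)+A_\zeta(t)\ge4tr(1-r)$.*

*(d) Let $r,b_*$ be given by (1.2), and put $A_0=\kappa^2/a^2$, $B_*=\kappa^2/b_*^2$. Then $r^3A_0+B_*=4Tr(1-r)$. Moreover, there is $\zeta$ with $\operatorname{Im}\zeta<0$, $A_\zeta(0)=A_0$ and $A_\zeta(T)=B_*$.*

*Proof.* Differentiating (2.2) gives $(1+i\tau)^3=A'(1+i\tau)-2iA\tau'$. Its real and imaginary parts give (a). Part (b) follows by expanding $\operatorname{Re}[(1-i\tau)^2z^3]$.

For (c), put
$$z_1=1+i\frac{1-2r}{\sqrt3},\qquad z_0=e^{i\pi/3}z_1=r+i\frac{2-r}{\sqrt3}.$$
Then $z_0^3=-z_1^3$ and $\operatorname{Re}z_1^3=4r(1-r)$. Add the inequalities (b) at $(0,z_0)$ and at $(t,z_1)$. The terms containing $\zeta$ cancel, which gives (c).

For (d), the relations (1.2) read $r^2A_0=\frac{4T}3(1-2r)$ and $B_*=\frac{4T}3r(2-r)$. They give the stated identity, and also $B_*-r^2A_0e^{-2\pi i/3}=Tz_1^2$. Hence $\zeta=A_0(z_0/r)^{-2}$ satisfies $T+\zeta=B_*z_1^{-2}$. Now compare with (2.2). ∎

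## 3. Uniqueness: proof of Theorem 1(i)

The difference $w=u_1-u_2$ solves
$$w_t+w_{xxx}+(Vw)_x=0,\qquad V=\int_0^1f'(u_2+\theta w)\,d\theta, \tag{3.1}$$
with $V\in L^\infty$ and $V_x\in L^1_tL^\infty_x$. For $T<t\le T+1$, set $V=0$ and continue $w$ by the free Airy flow. Then $w\in C([0,T+1];L^2)$, and (3.1) holds on the longer interval.

### 3.1. A forward estimate

The following is a form of Kato's weighted energy estimate [9].

**Lemma 5.** *There is $C$ such that, for $\lambda\ge1$ and $0\le s<t\le T+1$,*
$$\sup_{s\le t'\le t}\|e^{\lambda x}w(t')\|_2^2+\int_s^t\|e^{\lambda x}w_x\|_2^2\,dt'\le e^{2(t-s)\lambda^3+C\lambda}\|e^{\lambda x}w(s)\|_2^2 .$$

*Proof.* Let $\varphi=e^{2\lambda x}/(1+\epsilon e^{2\lambda x})$ and $\vartheta=\varphi''/(2\varphi')$. The derivative $\varphi'$ is a multiple of a translate of $\operatorname{sech}^2(\lambda x)$, and
$$0<\varphi'\le2\lambda\varphi,\qquad|\vartheta|\le\lambda,\qquad \frac{3(\varphi'')^2}{4\varphi'}-\frac{\varphi'''}2=\lambda^2\varphi'.$$
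Multiplying (3.1) by $2\varphi w$ and integrating gives
$$\frac d{dt}\int\varphi w^2+3\int\varphi'w_x^2=\int(\varphi'''+V\varphi'-V_x\varphi)w^2 .$$
Completing the square and integrating the cross term by parts, we obtain
$$\begin{aligned}\frac d{dt}\int\varphi w^2+3\int\varphi'(w_x+\vartheta w)^2&=\int\big((\lambda^2+V)\varphi'-V_x\varphi\big)w^2\\&\le\big(2\lambda^3+C\lambda+\|V_x(t)\|_\infty\big)\int\varphi w^2 .\end{aligned}$$

To justify this computation, apply it to a spatial mollification $w_\delta$. This solves (3.1) with the error $\partial_x(Vw_\delta-(Vw)_\delta)$, which tends to $0$ in $L^1_tL^2_x$ by Friedrichs' commutator lemma. Since $\varphi$ is bounded, the contribution of the error vanishes in the limit.

Apply Gronwall's inequality, let $\delta\to0$, and then let $\epsilon\to0$. Polynomial factors in $\lambda$ are absorbed in $e^{C\lambda}$. ∎

Put $A_0=\kappa^2/a^2$ and $B_0=\kappa^2/b^2$. By (1.3) and (2.1),
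$$\|e^{\lambda x}w(0)\|_2\le Ce^{A_0\lambda^3},\qquad\|e^{\lambda x}w(T)\|_2\le Ce^{B_0\lambda^3}. \tag{3.2}$$
By Lemma 5 we may therefore define $W(t,x)=-\int_x^\infty w(t,x')\,dx'$. Young's inequality gives $\|e^{\lambda x}W\|_2\le\lambda^{-1}\|e^{\lambda x}w\|_2$. Moreover,
$$W_t+W_{xxx}+VW_x=0. \tag{3.3}$$
Indeed, the left side is independent of $x$ by (3.1), and translating a test function to $+\infty$ shows that it is zero. Lemma 5 controls $W$, $W_x$ and $W_{xx}$ in weighted $L^2_{t,x}$.

### 3.2. A local Carleman estimate

For a smooth real function $\psi(t,y)$, write $\lambda=\psi_y$ and
$$\sigma(\xi)=3\lambda\xi^2-\lambda^3-\psi_t,\qquad \beta(\xi)=\psi_{tt}+6(\lambda^2-\xi^2)\psi_{ty}+9(\lambda^2+\xi^2)^2\psi_{yy}.$$
Call $\psi$ *pseudoconvex at $p$* if, at the point $p$, we have $\lambda>0$ and $\beta(\xi)>0$ for every real zero $\xi$ of $\sigma$. For $h>0$ let $D=h\partial_y$.

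**Lemma 6.** *Suppose $\psi$ is pseudoconvex at $p$. Then there are a neighbourhood $\Omega$ of $p$ and a constant $C$ such that, for all small $h$,*
$$h\sum_{j=0}^2\|e^{\psi/h}D^jZ\|^2\le C\|e^{\psi/h}(h\partial_t+D^3)Z\|^2 .$$
*The norms are those of $L^2(dt\,dy)$. The estimate holds for every $Z$ compactly supported in $\Omega$ such that $Z$, $Z_y$, $Z_{yy}$ and $(h\partial_t+D^3)Z$ belong to $L^2$.*

*Proof.* By mollification we may assume that $Z$ is smooth. Put $v=e^{\psi/h}Z$. The conjugated operator is $h\partial_t-\psi_t+(D-\lambda)^3=\mathsf S+\mathsf A$, where
$$\begin{aligned}\mathsf S&=-(D^2\lambda+D\lambda D+\lambda D^2)-\lambda^3-\psi_t,\\ \mathsf A&=h\partial_t+D^3+D\lambda^2+\lambda D\lambda+\lambda^2D .\end{aligned}$$
Products here denote compositions. The operator $\mathsf S$ is symmetric and $\mathsf A$ is antisymmetric. Hence, whenever $0<Kh\le1$,
$$\|(\mathsf S+\mathsf A)v\|^2\ge\|\mathsf Sv\|^2+\langle[\mathsf S,\mathsf A]v,v\rangle\ge h\langle Qv,v\rangle,\qquad Q=K\mathsf S^2+h^{-1}[\mathsf S,\mathsf A].$$

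The operator $h^{-1}[\mathsf S,\mathsf A]$ is a polynomial in $D$ of degree at most four. Its coefficients are smooth in $(t,y)$ and polynomial in $h$. Treat $D$ as a commuting variable, and put $\mathsf s=-3\lambda D^2-\lambda^3-\psi_t$ and $\mathsf a=D^3+3\lambda^2D$. At $h=0$ this polynomial equals
$$-\mathsf s_t+\mathsf s_D\mathsf a_y-\mathsf a_D\mathsf s_y=\psi_{tt}+6\psi_{ty}(\lambda^2+D^2)+9\psi_{yy}(\lambda^2-D^2)^2 .$$
So $Q$, with its coefficients frozen at $p$ and $h=0$, has symbol $K\sigma(\xi)^2+\beta(\xi)$ under the substitution $D=i\xi$.

The quotients $\sigma^2/(1+\xi^2)^2$ and $\beta/(1+\xi^2)^2$ are continuous on $[-\infty,\infty]$. The first is positive at $\pm\infty$, and the second is positive wherever the first vanishes. We can therefore fix $K,c>0$ such that
$$K\sigma^2+\beta\ge2c(1+\xi^2+\xi^4).$$
By Plancherel's theorem, the frozen quadratic form is at least $2c\sum_{j\le2}\|D^jv\|^2$. After at most two integrations by parts, it differs from $\langle Qv,v\rangle$ by at most $C(h+\operatorname{diam}\Omega)\sum_{j\le2}\|D^jv\|^2$. Take $\Omega$ and $h$ small, and use $e^{\psi/h}D^jZ=(D-\lambda)^jv$. ∎

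### 3.3. The rate function

For an open set $\Omega\Subset(0,T+1)\times\mathbb R$ and real $R>0$, put
$$M_R(\Omega)^2=\iint_{(t,x/R)\in\Omega}\big(W^2+W_x^2+W_{xx}^2\big)\,dt\,dx .$$
Define
$$\Psi(p)=\sup_{\Omega\ni p}\ \liminf_{R\to\infty}\big(-R^{-3/2}\log M_R(\Omega)\big).$$
This function is lower semicontinuous by definition. Lemma 5 with $\lambda=1$ gives $M_R(\Omega)\le Ce^{CR}$, so $0\le\Psi\le\infty$. Rescaling $R$ shows that
$$\Psi(t,y)=\alpha(t)y^{3/2}\quad\text{for }y>0,\qquad\text{where }\alpha(t)=\Psi(t,1).$$

Let $\Omega$ be the square of half-side $\epsilon$ centred at $(t,1)$. By Lemma 5 and (3.2),
$$M_R(\Omega)\le C\exp\big(-\lambda(1-\epsilon)R+(A_0+t+\epsilon)\lambda^3+C\lambda\big).$$
Choose $\lambda^2=R/(3(A_0+t))$, let $R\to\infty$, and then let $\epsilon\to0$. The same argument applies starting from time $T$. We obtain
$$\alpha(t)\ge\frac{\kappa}{\sqrt{A_0+t}}\quad(t>0),\qquad\alpha(t)\ge\frac\kappa{\sqrt{B_0+t-T}}\quad(t>T). \tag{3.4}$$

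**Lemma 7.** *If $\psi$ is smooth, $\psi\le\Psi$ near $p$, and $\psi(p)=\Psi(p)$, then $\psi$ is not pseudoconvex at $p$.*

*Proof.* Suppose it is. Subtracting $|(t,y)-p|^4$, we may assume that $\psi<\Psi$ in a punctured neighbourhood of $p$. Take a small $\Omega$ as in Lemma 6, and $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $p$.

Let $h=R^{-3/2}$ and $\widetilde W(t,y)=W(t,Ry)$. Equation (3.3) becomes
$$(h\partial_t+D^3)\widetilde W=-h^{2/3}V(t,Ry)\,D\widetilde W .$$
Apply Lemma 6 to $Z=\chi\widetilde W$. The potential contributes at most $Ch^{4/3}\|e^{\psi/h}DZ\|^2$, plus a term supported in $\operatorname{supp}\nabla\chi$. The first contribution is absorbed by the left side, because $h^{4/3}=o(h)$. Thus
$$h\sum_{j\le2}\|e^{\psi/h}D^jZ\|^2\le C\sum_{j\le2}\iint_{\operatorname{supp}\nabla\chi}e^{2\psi/h}|D^j\widetilde W|^2\,dt\,dy. \tag{3.5}$$

We have $\psi<\Psi$ on the compact set $\operatorname{supp}\nabla\chi$. It can therefore be covered by finitely many open sets $\Omega_k$, with numbers $c_k>\sup_{\Omega_k}\psi$, such that $M_R(\Omega_k)\le e^{-c_k/h}$ for large $R$. The change of variables produces only powers of $R$. Hence the right side of (3.5) is $O(e^{-2\eta/h})$ for some $\eta>0$.

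Let $\Omega'$ be a neighbourhood of $p$ on which $\chi=1$ and $\psi\ge\psi(p)-\eta/2$. Then (3.5) gives
$$M_R(\Omega')\le CR^Ce^{-(\psi(p)+\eta/2)/h}.$$
So $\Psi(p)\ge\psi(p)+\eta/2$, a contradiction. ∎

### 3.4. Sliding the barriers

Consider $\psi=\kappa\widetilde A(t)^{-1/2}y^{3/2}$ with $\widetilde A>0$, and put $P=\widetilde A'$. At $y=1$ we have $\lambda=(3\widetilde A)^{-1/2}$ and
$$\psi_t=-\lambda^3P,\quad\psi_{ty}=-\tfrac32\lambda^3P,\quad\psi_{yy}=\tfrac12\lambda,\quad\psi_{tt}=-\lambda^3\widetilde A''+\tfrac92\lambda^5P^2 .$$
The equation $\sigma=0$ means $\xi^2=\lambda^2(1-P)/3$. At such $\xi$,
$$\beta=\lambda^5\big[2(1-P)(4-P)-3\widetilde A\widetilde A''\big].$$
Now let $\widetilde A(t)=\rho A_\zeta(t-s)$ with $0<\rho<1$. Lemma 4(a) gives $P\le\rho$ and
$$3\widetilde A\widetilde A''=2(\rho-P)(4\rho-P)<2(1-P)(4-P).$$
So this weight is pseudoconvex at $(t,1)$ for every $t>s$.

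Since $b>b_*$, Lemma 4(d) gives $r^3A_0+B_0<4Tr(1-r)$. Choose $0<\delta<\min(1,T)$, and then $\rho<1$ close to $1$, so that
$$\rho\big[4Tr(1-r)-r^3(A_0+2\delta)\big]>B_0+\delta, \tag{3.6}$$
$$\rho(A_0+\delta+t)>A_0+t\qquad(0\le t\le T+1). \tag{3.7}$$
Fix $s\in(0,\delta)$. On $J=[s,T+\delta]$ define, for $\mu\ge0$,
$$g_\mu(t)=\kappa\big(\rho A_{\zeta_\mu}(t-s)\big)^{-1/2},\qquad\zeta_\mu=\frac{A_0+2\delta}{(1+i\mu)^2}.$$
This family is jointly continuous in $(\mu,t)$ and has three properties.

1. Since $A_{\zeta_0}(t-s)=A_0+2\delta+t-s$, the bounds (3.4) and (3.7) give $g_0<\alpha$ on $J$.
2. For every $\mu$, we have $g_\mu(s)=g_0(s)<\alpha(s)$.
3. For every $\mu$, we have $g_\mu(T+\delta)<\kappa(B_0+\delta)^{-1/2}\le\alpha(T+\delta)$. This follows from Lemma 4(c), (3.6) and (3.4), because $T+\delta-s>T$.

We claim that $g_\mu<\alpha$ on $J$ for all $\mu$. The set of $\mu$ for which this holds contains $0$, and it is open because $\alpha$ is lower semicontinuous. If the claim fails, let $\mu$ be the least value at which it fails. Then $g_\mu\le\alpha$ on $J$, with equality at some $t_0$. By properties 2 and 3, $t_0$ is an interior point of $J$. The pseudoconvex function $g_\mu(t)y^{3/2}$ then touches $\Psi$ from below at $(t_0,1)$, contradicting Lemma 7.

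As $\mu\to\infty$ we have $\zeta_\mu\to0$, and so $A_{\zeta_\mu}(t-s)\to t-s$ for $t>s$. Hence $\alpha(t)\ge\kappa(t-s)^{-1/2}$ whenever $0<s<t<\delta$. Letting $s\uparrow t$, we conclude that
$$\Psi(t,y)=\infty\qquad\text{for }0<t<\delta,\ y>0. \tag{3.8}$$

### 3.5. Conclusion

Let $0<t_0<\delta$. The function $\psi=y+y^2$ is pseudoconvex at $(t_0,0)$, since there $\lambda=1$ and $\beta=18(1+\xi^2)^2$. It lies below $\Psi$ near this point: use (3.8) for $y>0$, and $\psi\le0\le\Psi$ for $-1\le y\le0$. Lemma 7 therefore forces $\Psi(t_0,0)>0$.

It follows that $M_R(I\times(-\epsilon,\epsilon))\to0$ for some open interval $I\ni t_0$ and some $\epsilon>0$. This quantity is nondecreasing in $R$, so it vanishes for all $R$. Thus $w(t)=0$ for $0<t<\delta$. By continuity $w(0)=0$, and Lemma 5 gives $w\equiv0$. ∎

## 4. Existence: proof of Theorem 1(ii)

By Lemma 4(d), it suffices to prove the following.

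**Proposition 8.** *Let $\operatorname{Im}\zeta<0$ and $T>0$. Then (1.1) has a nonzero real solution $u\in C([0,T];H^2)$, with Schwartz initial data, such that*
$$\sup_{0\le t\le T}\big\|\exp\big(\kappa A_\zeta(t)^{-1/2}x_+^{3/2}\big)u(t)\big\|_2<\infty .$$

### 4.1. Notation

Write $A=A_\zeta$ and $\tau=\tau_\zeta$. Then $\tau>0$ and $\tau'<0$ on $[0,T]$. Put $\tau_0=\tau(0)$ and $\tau_1=\tau(T)$. Let $z=\lambda+i\xi$, $\Pi=\{\lambda>0\}$, and
$$\widehat g(z)=\int e^{zx}g(x)\,dx .$$
The Airy group $U(t)$ has multiplier $e^{tz^3}$.

We use the following form of the Paley–Wiener theorem. Let $g\in L^2$. Suppose $\widehat g(i\xi)$ extends to a function that is continuous on $\overline\Pi$, holomorphic in $\Pi$, and polynomially bounded on vertical strips. Then
$$2\pi\|e^{\lambda x}g\|_2^2=\int|\widehat g(\lambda+i\xi)|^2d\xi \tag{4.1}$$
whenever the right side is finite. To see this, pair $g$ with a test function and shift the contour.

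On $\overline\Pi$ define
$$m_t(z)=A(t)\lambda^3-t\operatorname{Re}z^3,\qquad H(z)=\operatorname{Re}\big(\zeta(\lambda+i|\xi|)^3\big).$$
By Lemma 4(a) and (b), there is $\eta>0$ such that, for $0\le t\le T$,
$$\partial_tm_t=3\lambda(\xi^2-\tau(t)^2\lambda^2),\qquad H\le m_t,\qquad m_t-H\ge\eta|\xi|^3\ \text{ if }|\xi|\ge2\tau_0\lambda. \tag{4.2}$$

Let $\Sigma=\{z\ne0:\tau_1\lambda\le|\xi|\le\tau_0\lambda\}$. On $\Sigma$ define $t_*(z)\in[0,T]$ by $\tau(t_*)=|\xi|/\lambda$. Set $t_*=0$ where $|\xi|>\tau_0\lambda$, and $t_*=T$ where $|\xi|<\tau_1\lambda$. Then $t_*$ is locally Lipschitz on $\overline\Pi\setminus\{0\}$, with $|\nabla t_*|\le C/|z|$. By (4.2) and Lemma 4(b),
$$m_s(z)\le m_t(z)\ \text{ for $s$ between $t_*(z)$ and $t$},\qquad m_{t_*(z)}(z)=H(z)\ \text{ on }\Sigma. \tag{4.3}$$

### 4.2. A holomorphic function of size $e^H$

Write $\zeta=d-ic$ with $c>0$, and put $r_0=\min(1,c^{-1/3})$. Using principal branches, define
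$$E(z)=\frac{\exp\big(dz^3-z^{-1/2}+\omega-\omega\ell\big)}{\Gamma(\frac12-\omega)},\qquad\omega=\frac{cz^3}\pi,\quad\ell=\log\frac c\pi+3\log z .$$
Then $E(\bar z)=\overline{E(z)}$. In the sector $|\arg z|\le7\pi/12$, the function $E$ vanishes to infinite order at $0$. Its other zeros in this sector are real and larger than $r_0$.

Fix a small $\epsilon>0$. For $\epsilon\le\arg z\le7\pi/12$ we have $\log(-\omega)=\ell-i\pi$, and Stirling's formula gives, as $|z|\to\infty$,
$$E(z)=\big((2\pi)^{-1/2}+o(1)\big)e^{\zeta z^3}.$$
For $|\arg z|\le\pi/6$, the reflection formula and Stirling's formula give
$$E(z)=\big((2/\pi)^{1/2}+o(1)\big)e^{dz^3}\cos(cz^3).$$
Consequently
$$|E|\le Ce^H\ \text{ on }\overline\Pi,\qquad|E|\ge C^{-1}e^H\ \text{ on }\Sigma\cap\{|z|\ge r_0/2\}. \tag{4.4}$$
These asymptotics and Cauchy's estimates show that $\xi\mapsto E(i\xi)$ is a Schwartz function. Hence $E(i\xi)=\widehat\phi(i\xi)$ for a nonzero real Schwartz function $\phi$.

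### 4.3. The inhomogeneous linear problem

For real functions on $[0,T]\times\mathbb R$, set
$$\|u\|_Y=\sup_{t,\ \lambda\ge1}e^{-A(t)\lambda^3-\lambda}\|e^{\lambda x}u(t)\|_2,\qquad\|g\|_Z=\sup_{t,\ \lambda\ge0}e^{-A(t)\lambda^3/2}\|e^{\lambda x}g(t)\|_1 .$$
Let $Z$ be the space of real $g\in C([0,T];L^1)$ with $\|g\|_Z<\infty$.

**Lemma 9.** *We have $\|U(t)\phi\|_Y<\infty$. There is a linear map $\mathcal K$ from $Z$ to the real Schwartz functions, with $\|\mathcal Kg\|_{H^2}\le C\|g\|_Z$, that has the following property. If $g\in Z$ and $g_x\in L^1_tH^2$, then*
$$u(t)=U(t)\mathcal Kg-\int_0^tU(t-s)g_x(s)\,ds$$
*satisfies $\|u\|_Y\le C\|g\|_Z$.*

*Proof.* The construction is linear in $g$, and in the estimates we assume $\|g\|_Z=1$. The transform $\widehat g(s,z)$ is continuous on $[0,T]\times\overline\Pi$ and holomorphic in $z\in\Pi$. It is bounded by $e^{A(s)\lambda^3/2}$.

*Construction of $\mathcal K$.* Let $\chi(z)$ be smooth, real and radial, equal to $0$ for $|z|\le r_0/2$ and to $1$ for $|z|\ge r_0$. Put
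$$G(t,z)=\int_0^te^{-sz^3}z\,\widehat g(s,z)\,ds,\qquad F_0(z)=-\chi(z)\,G(t_*(z),z).$$
The function $F_0$ is locally Lipschitz, and it vanishes where $|\xi|\ge\tau_0\lambda$. Almost everywhere,
$$\bar\partial F_0=-\chi\,e^{-t_*z^3}z\,\widehat g(t_*,z)\,\bar\partial t_*-(\bar\partial\chi)\,G(t_*,z).$$
The first term is supported in $\Sigma$. By (4.3) it is bounded there by $Ce^{H-A(t_*)\lambda^3/2}$. The second term is bounded and supported in $r_0/2\le|z|\le r_0$, where $E$ has no zeros.

Let $q=\bar\partial F_0/E$ on these two sets, and $q=0$ elsewhere in $\mathbb C$. By (4.4), $|q|\le Ce^{-\eta'|z|^3}$ for some $\eta'>0$. Hence the Cauchy transform
$$\mathcal Cq(z)=\frac1\pi\iint\frac{q(z')}{z-z'}\,d\lambda'\,d\xi'$$
is continuous, is bounded by a constant, and satisfies $\bar\partial\mathcal Cq=q$. By Weyl's lemma,
$$F=F_0-E\,\mathcal Cq$$
is holomorphic in $\Pi$. It is continuous on $\overline\Pi$. Every step respects complex conjugation, so $F(\bar z)=\overline{F(z)}$.

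The support of $q$ is at positive distance from the imaginary axis. So $\mathcal Cq(i\xi)$ is smooth, with bounded derivatives. Since $F_0(i\xi)=0$, the function $F(i\xi)=-E(i\xi)\,\mathcal Cq(i\xi)$ is Schwartz and is bounded by $C|E(i\xi)|$. Define $\mathcal Kg$ by $\widehat{\mathcal Kg}(i\xi)=F(i\xi)$. This is a real Schwartz function with $\|\mathcal Kg\|_{H^2}\le C$.

*The weighted estimate.* The transform of $u(t)$ extends to $\overline\Pi$ as $e^{tz^3}(F(z)+G(t,z))$. For $|z|\ge1$ this equals
$$\widehat u(t,z)=\int_{t_*(z)}^te^{(t-s)z^3}z\,\widehat g(s,z)\,ds-e^{tz^3}E(z)\,\mathcal Cq(z).$$
Therefore
$$e^{-A(t)\lambda^3}|\widehat u(t,z)|\le|z|\,\Big|\int_{t_*}^te^{m_s-m_t}ds\Big|+Ce^{H-m_t}. \tag{4.5}$$
By (4.2) and (4.3), the right side is at most $C|z|$. In particular (4.1) applies.

Now let $\lambda\ge1$. If $|\xi|\le2\tau_0\lambda$, the right side of (4.5) is at most $C\lambda$. If $|\xi|\ge2\tau_0\lambda$, then $t_*=0$ and $\partial_sm_s\ge2\xi^2$, so it is at most $C/|\xi|$. Integrating in $\xi$ gives
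$$\|e^{\lambda x}u(t)\|_2\le C\lambda^{3/2}e^{A(t)\lambda^3}.$$
Hence $\|u\|_Y\le C$. The estimate of the last term in (4.5) also proves $\|U(t)\phi\|_Y<\infty$. ∎

### 4.4. The nonlinear problem

On the time interval $[0,T]$, set
$$\|u\|_X=\|u\|_{L^\infty_tH^2}+\|u_{xxx}\|_{L^\infty_xL^2_t}+\|u\|_{L^2_xL^\infty_t}.$$
We use two estimates of Kenig, Ponce and Vega [10]:
$$\|\partial_xU(t)u_0\|_{L^\infty_xL^2_t}\le C\|u_0\|_2,\qquad\|U(t)u_0\|_{L^2_xL^\infty_t}\le C_T\|u_0\|_{H^s}\quad(s>3/4).$$
They give $\|U(t)u_0\|_X\le C\|u_0\|_{H^2}$. By Minkowski's inequality, the Duhamel integral maps $L^1_tH^2$ boundedly into $X$.

Let $\mathcal X$ be the Banach space of real $u\in C([0,T];H^2)$ with $\|u\|=\|u\|_X+\|u\|_Y<\infty$. We claim that, for $\|u\|,\|v\|\le1$,
$$\|\partial_x(f(u)-f(v))\|_{L^2_tH^2}+\|f(u)-f(v)\|_Z\le C(\|u\|+\|v\|)\|u-v\|. \tag{4.6}$$

For the first norm, note that
$$\partial_x^3f(u)=f'(u)u_{xxx}+3f''(u)u_xu_{xx}+f'''(u)u_x^3 .$$
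The top-order part of the difference is bounded pointwise by $C|u-v||u_{xxx}|+C|v||(u-v)_{xxx}|$. It is estimated by placing one factor in $L^2_xL^\infty_t$ and the other in $L^\infty_xL^2_t$. All other terms are at least quadratic and are controlled by the embedding $H^2\subset W^{1,\infty}$.

For the second norm, use $|f(u)-f(v)|\le C(|u|+|v|)|u-v|$. For all $\lambda\ge0$,
$$\|e^{\lambda x/2}u(t)\|_2\le C\|u\|\,e^{A(t)\lambda^3/8+\lambda/2},$$
where for $\lambda\le2$ we use $e^{\lambda x/2}\le1+e^x$. The Cauchy–Schwarz inequality and the bound $e^{A(t)\lambda^3/4+\lambda}\le Ce^{A(t)\lambda^3/2}$ complete the proof of (4.6). Also $f(u)\in C([0,T];L^1)$, so $f(u)\in Z$.

By Lemma 9 and (4.6), for small $\epsilon>0$ the map
$$u\longmapsto U(t)\big(\epsilon\phi+\mathcal Kf(u)\big)-\int_0^tU(t-s)\,\partial_xf(u(s))\,ds$$
is a contraction of the closed ball of radius $2\epsilon\|U(t)\phi\|$ in $\mathcal X$. Its fixed point $u$ solves (1.1), with the Schwartz initial datum $\epsilon\phi+\mathcal Kf(u)$. Since $\|u-\epsilon U(t)\phi\|\le C\epsilon^2$, we have $u\ne0$.

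Finally, replace $u(t,x)$ by $u(t,x+3)$, which is again a solution. Then $\|e^{\lambda x}u(t)\|_2\le Ce^{A(t)\lambda^3-2\lambda}$ for $\lambda\ge1$. For large integers $n$, choose $\lambda=\sqrt{n/(3A(t))}$. By the equality case of (2.1),
$$\|u(t)\|_{L^2(n-1,n)}\le C\exp\Big(-\kappa A(t)^{-1/2}n^{3/2}-\sqrt{n/(3A(t))}\Big).$$
Multiplying by the weight and summing over $n$ proves Proposition 8, and hence Theorem 1(ii). ∎

## 5. Proof of Corollary 2

(a) Apply Theorem 1 with $a=b=c_0/2$. In (1.2), $a$ increases and $b_*$ decreases as $r$ increases. They are equal when $r^4-2r^3-2r+1=0$, that is, when $r+r^{-1}=1+\sqrt3$. At this point
$$(9a^2T)^{-2}=\frac{(1-2r)(2-r)}r=2(r+r^{-1})-5=2\sqrt3-3,$$
which gives the stated constant.

(b) Here $\|e^{\lambda x}w(0)\|_2\le Ce^{C\lambda}$. Lemma 5 with $\lambda^2=X/(3t)$ shows that the upper limit is at most $-\kappa/\sqrt t$.

Suppose it were smaller. Then $e^{bx_+^{3/2}}w(t)\in L^2$ for some $b>\kappa/\sqrt t$. By (1.2), $b_*(a,t)\to\kappa/\sqrt t$ as $a\to\infty$. So Theorem 1(i) applies on $[0,t]$ with $a$ large and gives $w(0)=0$, a contradiction. ∎

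## 6. The Schrödinger equation: proof of Theorem 3

### 6.1. Uniqueness for $\gamma>1/(4T)$

Let $v$ be a solution with the stated bound. Then $|\mathcal N(v)|\le C|v|$, and $\|e^{\lambda x}v(t)\|_2\le Ce^{\lambda^2/(4\gamma)}$ for $\lambda\ge1$. For $\theta\in C_c^\infty(0,T)$,
$$\big(\partial_t-i(\partial_x-\lambda)^2\big)(\theta e^{\lambda x}v)=e^{\lambda x}\big(\theta'v+i\theta\mathcal N(v)\big).$$
The symbol of the operator on the left has real part $-2\lambda\xi$. Plancherel's theorem therefore gives $\|\theta e^{\lambda x}v_x\|_{L^2_{t,x}}\le C_\theta\lambda e^{\lambda^2/(4\gamma)}$.

Define $\Psi$ on $(0,T)\times\mathbb R$ as in §3.3, with density $|v|^2+|v_x|^2$ and with $R^2$ in place of $R^{3/2}$. Then $\Psi\ge0$, and $\Psi=\alpha(t)y^2$ for $y>0$. The choice $\lambda=2\gamma R$ gives $\alpha\ge\gamma$.

With $h=R^{-2}$, the rescaled solution satisfies $|(h\partial_t-iD^2)\widetilde v|\le Ch|\widetilde v|$. Conjugating by $e^{\psi/h}$ and writing $\lambda=\psi_y$, we obtain
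$$\mathsf S=i(D\lambda+\lambda D)-\psi_t,\qquad\mathsf A=h\partial_t-iD^2-i\lambda^2 .$$
The leading symbols of $\mathsf S$ and $h^{-1}[\mathsf S,\mathsf A]$ are
$$\sigma=-2\lambda\xi-\psi_t,\qquad\beta=\psi_{tt}+4\xi\psi_{ty}+4(\lambda^2+\xi^2)\psi_{yy}.$$
Define pseudoconvexity using these symbols. It implies $K\sigma^2+\beta\ge2c(1+\xi^2)$ for some $K,c>0$. So the proof of Lemma 6 applies to $h\partial_t-iD^2$, with sums over $j\le1$. The proof of Lemma 7 also applies, since the nonlinear term now contributes a factor $h^2=o(h)$.

For $\psi=g(t)y^2$ with $g>0$, at $y=1$ and $\sigma=0$ we find
$$\beta=g''-\frac{3(g')^2}{2g}+32g^3 .$$
This is the differential expression that appears in [3]. For
$$g_c(t)=\frac{\rho\,c}{4(c^2+(t-t_0)^2)},\qquad c>0,$$
it equals $32(1-\rho^{-2})g_c^3$, which is positive when $\rho>1$.

Choose $0<L<T/2$ and $\rho>1$ with $\rho/(8L)<\gamma$, and let $L<t_0<T-L$. For large $c$ we have $g_c<\gamma\le\alpha$ on $[t_0-L,t_0+L]$. For every $c$ we have $g_c(t_0\pm L)\le\rho/(8L)<\gamma$. As in §3.4, Lemma 7 prevents a first contact as $c$ decreases. Letting $c\to0$ gives $\alpha(t_0)=\infty$.

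The weight $y+y^2$ is again pseudoconvex at $y=0$. So the argument of §3.5 gives $v(t)=0$ for $L<t<T-L$. Since $\big|\frac d{dt}\|v\|_2^2\big|\le C\|v\|_2^2$, we conclude that $v\equiv0$.

### 6.2. Existence for $\gamma=1/(4T)$

We follow §4. The free group $U(t)$ now has multiplier $e^{itz^2}$. Put
$$E(z)=e^{T(1-i)z^2/2},\quad H=\log|E|,\quad\tau(t)=1-\frac{2t}T,\quad A(t)=\frac T2\big(1+\tau(t)^2\big)\le T,$$
and $m_t=A(t)\lambda^2-\operatorname{Re}(itz^2)$. Then $E=\widehat\phi$ for a Gaussian $\phi$, and
$$m_t-H=\tfrac T2(\xi-\tau(t)\lambda)^2,\qquad\partial_tm_t=2\lambda(\xi-\tau(t)\lambda).$$
On $\Sigma=\{z\ne0:|\xi|\le\lambda\}$ define $t_*$ by $\tau(t_*)=\xi/\lambda$. Set $t_*=0$ for $\xi>\lambda$ and $t_*=T$ for $\xi<-\lambda$. Then (4.3) holds. For complex-valued functions we use the norms
$$\|v\|_Y=\sup_{t,\ \lambda\ge1}e^{-A(t)\lambda^2-\lambda}\|e^{\lambda x}v(t)\|_2,\qquad\|g\|_Z=\sup_{t,\ \lambda\ge0}e^{-3A(t)\lambda^2/4}\|e^{\lambda x}g(t)\|_1 .$$

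Let $g\in Z\cap L^1_tH^1$ and $G(t,z)=\int_0^te^{-isz^2}\widehat g(s,z)\,ds$. Define $F_0$, $q$, $F$ and $\mathcal Kg$ as in Lemma 9, with $r_0=1$ and with $q=0$ outside $\Pi$. By (4.3), $|q|\le C\|g\|_Ze^{-\eta'|z|^2}$. So $F$ is continuous on $\overline\Pi$ and holomorphic in $\Pi$. On the imaginary axis,
$$F(i\xi)=-\chi(i\xi)\mathbf 1_{\xi<0}\,G(T,i\xi)-E(i\xi)\,\mathcal Cq(i\xi).$$
Hence $\|\mathcal Kg\|_{H^1}\le C(\|g\|_{L^1_tH^1}+\|g\|_Z)$.

Let $v=U(t)\mathcal Kg+\int_0^tU(t-s)g(s)\,ds$. For $|z|\ge1$, the analogue of (4.5) is
$$e^{-A(t)\lambda^2}|\widehat v(t,z)|\le C\|g\|_Z\Big(\Big|\int_{t_*}^te^{m_s-m_t}ds\Big|+e^{H-m_t}\Big).$$
The expression in parentheses is bounded. When $\lambda\ge1$ and $|\xi|\ge2\lambda$, it is $O(1/|\xi|)$, because then $|\partial_sm_s|\ge|\xi|$ and $m_t-H\ge T\xi^2/8$. By (4.1), $\|v\|_Y\le C\|g\|_Z$. Likewise $\|U(t)\phi\|_Y<\infty$.

Put $\|v\|=\|v\|_{C_tH^1}+\|v\|_Y$. For $\|v_1\|,\|v_2\|\le1$ we have
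$$\|\mathcal N(v_1)-\mathcal N(v_2)\|_{L^1_tH^1}+\|\mathcal N(v_1)-\mathcal N(v_2)\|_Z\le C(\|v_1\|+\|v_2\|)\|v_1-v_2\|.$$
The first term is controlled because $H^1\subset L^\infty$, $D\mathcal N$ is locally Lipschitz, and $D\mathcal N(0)=0$. The second follows from the Cauchy–Schwarz inequality and the bound $e^{A(t)\lambda^2/2+\lambda}\le Ce^{3A(t)\lambda^2/4}$.

For small $\epsilon>0$, the contraction principle now gives a nonzero solution of
$$v=U(t)\big(\epsilon\phi+\mathcal K(i\mathcal N(v))\big)+i\int_0^tU(t-s)\mathcal N(v(s))\,ds,$$
and hence of (1.4). After replacing $v(t,x)$ by $v(t,x+3)$, we have $\|e^{\lambda x}v(t)\|_2\le Ce^{T\lambda^2-2\lambda}$ for $\lambda\ge1$. For large $n$, the choice $\lambda=n/(2T)$ gives
$$\|v(t)\|_{L^2(n-1,n)}\le Ce^{-n^2/(4T)-n/(2T)}.$$
Summing over $n$ yields $\sup_t\|e^{x_+^2/(4T)}v(t)\|_2<\infty$. The same solution serves for every smaller $\gamma$. ∎
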